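# Dynamical arrest of hard spheres in high dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

In this paper we prove the dynamical arrest predicted by replica theory for ordinary hard spheres, with no disorder in the Hamiltonian, in the limit of high dimension $d$. We construct the supercooled liquid in a generic periodic box at every packing fraction $\varphi=\hat\varphi\,d\,2^{-d}$ with $\hat\varphi$ fixed. It has the second virial entropy and a stretched exponential lifetime. For $\hat\varphi\ge\hat\varphi_d\simeq4.8067$ its Monte Carlo dynamics is arrested: at all rescaled times the mean square displacement is at most the cage size given by the replica equation. The converse, diffusion below $\hat\varphi_d$, is not proved.

## 1 Introduction

A microscopic theory of glasses should start from identical particles and deduce that at high density they stop moving. Mézard and Parisi [1] proposed to detect this arrest through the correlations between replicas, in the limit $m\to1$. Their hypernetted chain closure gave a transition numerically, but poor thermodynamics. Neither the closure nor the relation between the static criterion and the dynamics was under control.

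Later schemes bind the replicas into molecules [2,3,4]. For $d\to\infty$ they give an equation for the cage size, with a solution when $\hat\varphi\ge\hat\varphi_d\simeq4.8067$ [3,5,6]. Dynamical mean field theory gives the same threshold [7]. These derivations are believed to be exact, but they are not proofs. They also assume that a uniform liquid exists at these densities, although a crystal may be more stable. Random shifts between pairs of particles remove this difficulty [8], at the price of quenched disorder.

The rigorous results for true spheres concern other questions. Rapid mixing of a heat bath dynamics is known up to a density of order $d\,2^{-d}$ [9]. Random packings exist up to $\frac12d\ln d\,2^{-d}$, but they carry no equilibrium dynamics [10]. One tracer among fixed Poisson obstacles localizes at a reduced density of order $d$ [11]. To our knowledge, arrest at the replica threshold has not been proved for the hard sphere liquid itself.

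We give such a proof here, and it borrows several ideas. The liquid is a restricted ensemble in the sense of Penrose and Lebowitz [12]. We control it by one-sided martingale estimates like those of [10]. A reconstruction from noisy data serves as a slow variable, in the spirit of [13], and we analyse it by approximate message passing [14,15].

## 2 Selecting the liquid

We consider $N$ spheres of unit diameter in a box $\mathbb T=\mathbb R^d/\Lambda$ of volume $V$. Let $B_t\subset\mathbb R^d$ be the ball of radius $t$, and $\rho=N/V$. We fix $\hat\varphi=\rho\,{\rm vol}(B_1)/d$ and send $d\to\infty$ with
$$\ln d\ll\ln N\ll d .$$
Every power of $d$ is then $N^{o(1)}$. We put
$$h=(\ln N)^{2/3},\qquad R=1+h/d,\qquad r_0=(\ln N/d)^{1/4}.$$

We call the box *generic* if $\Lambda$ has no nonzero vector of length at most $R$, and if for all $y$ and $t$
$$\#\big((\Lambda+y)\cap B_t\big)\le(1+1/N)\big({\rm vol}(B_t)/V+N^{20}\big).\tag1$$
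A Haar random lattice is generic with probability $1-o(1)$. The first property follows from Siegel's mean value formula [16]. The second follows from a theorem of [17], used with $\epsilon=\delta=1/N$: for $d>25$, except with probability $\delta$, every ball with ${\rm vol}/V\ge2^{112}(\epsilon^2\delta)^{-6.5}d^3$ contains $(1\pm\epsilon){\rm vol}/V$ points of every translate of $\Lambda$. From now on the box is any fixed generic one.

Volumes $|\cdot|$ and integrals on $\mathbb T$ and its powers are normalized to total mass one. Let $B(y)$ be the set of points of $\mathbb T$ at distance less than 1 from $y$. Put $p=|B(y)|$ and $p_0={\rm vol}(B_1)/V=\hat\varphi d/N$.

Take a labelled packing $x$ and a set of labels $J$. Let $A_k^J$ be the space left available by the spheres of $J$ with label at most $k$, and define
$$w_k^J=(1-p)^{-\#\{j\in J:\,j\le k\}}\,\mathbf 1_{A_k^J},\qquad Z_k^J=\int w_k^J .$$
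We omit $J$ when it contains all the labels. For independent points, $Z_k$ would have mean one. We define the liquid by discarding the packings which leave anomalously much space available:
$$\mathcal L=\{x:\ W(x)\le N^{0.45}\},\qquad W=\sum_{k=0}^{N-1}\ln Z_k .$$
Let $\nu$ be the uniform measure on $\mathcal L$. It is the Gibbs measure conditioned on one global inequality.

Two spheres are *neighbours* through the vector $x_j+\lambda-x_i$, with $\lambda\in\Lambda$, if its length is at most $R$. In the *Poisson tree*, each vertex independently has children at the points of a Poisson process of intensity $\rho$ in the shell $1\le|r|\le R$ around it.

**Theorem 1.** *For every $\hat\varphi>0$:*

*(a) The excess entropy per sphere is $N^{-1}\ln|\mathcal L|=-\hat\varphi d/2+o(1)$.*

*(b) Take any Markov chain which moves one sphere at a time and is reversible for the uniform measure on all packings. Started from $\nu$, it can be coupled for $T$ steps to a chain reversible for $\nu$, with failure probability at most $Te^{-\sqrt N/2}$.*

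*(c) For fixed $k$, the neighbourhood of depth $k$ of any given sphere, with its bond vectors, is at total variation distance $o(1)$ from the Poisson tree of depth $k$.*

We now recall the replica prediction [3,5,6]. With $\Phi$ the normal distribution function, let
$$q(y)=\Phi\Big(\frac{y+\Delta/2}{\sqrt\Delta}\Big),\qquad\psi=\frac{q'}q,\qquad I(\Delta)=\int_{\mathbb R}e^yq\,\psi^2\,dy .$$
The cage equation at $m=1$ is
$$1/\hat\varphi=F(\Delta)\equiv\tfrac12\Delta I(\Delta).\tag2$$
An integration by parts gives its usual form, $F=-\Delta\,\partial_\Delta\int e^yq\ln q$. The function $F$ vanishes at $0$ and $\infty$, and $\hat\varphi_d=1/\max F\simeq4.8067$ [6].

The dynamics is the standard Monte Carlo one. At each step we pick a sphere at random, propose a displacement $\delta\sim\mathcal N(0,\eta^2\mathbb 1_d)$, and accept it if it creates no overlap. We allow any $N^{-1}\le\eta\le\eta_0d^{-2}$, with $\eta_0$ fixed. The rescaled time $\tau$ corresponds to $T=2\lfloor\tau N/(2d^2\eta^2)\rfloor$ steps. For a free sphere, $d$ times the mean square displacement would tend to $\tau$.

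**Theorem 2.** *Let $\hat\varphi\ge\hat\varphi_d$, and let $\Delta$ be the smallest solution of (2). Start the dynamics from $\nu$, and follow the positions in $\mathbb R^d$. Then for every sphere $i$ and every $\tau>0$,*
$$\limsup_{d\to\infty}\ d\;\mathbb E\,|x_i(T)-x_i(0)|^2\le\Delta .$$

The dynamics knows nothing about $\mathcal L$. Nor is the arrest caused by rejecting almost every move: for $\eta=\eta_0d^{-2}$, Theorem 1(c) gives a limiting acceptance rate $\exp(-\hat\varphi\eta_0/\sqrt{2\pi})$.

The programme has two parts. In the next section we prove Theorem 1 by comparing $\nu$ with random sequential adsorption. We then construct the centres of the cages and show that they do not move.

## 3 The comparison with sequential adsorption

### 3.1 The overlap of two balls

For $a\in\{1,R\}$, let $O_a(t)$ be the volume common to two balls of radius $a$ in $\mathbb R^d$ at distance $t$. Write $O_a(t)=\int_t^\infty(-O_a')$ and apply (1). For every $y$ this gives
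$$\sum_{\lambda:\,|y+\lambda|\ge r_0}O_a(|y+\lambda|)\le\Big(1+\frac1N\Big)\Big(\frac{{\rm vol}(B_a)^2}V+N^{20}O_a(r_0)\Big)\le\Big(1+\frac2N\Big)\frac{{\rm vol}(B_a)^2}V.\tag3$$
Indeed the intersection lies in a ball of radius $(a^2-r_0^2/4)^{1/2}$. So $O_a(r_0)\le{\rm vol}(B_a)e^{-dr_0^2/9}$, and $dr_0^2\gg\ln N$.

Taking $y=0$ shows that $p=p_0(1-O(p_0))$. It follows that
$$|B(y)\cap B(u)|\le(1+N^{-1/2})p^2\qquad\text{if }{\rm dist}(y,u)\ge r_0.\tag4$$

### 3.2 The available volume

Let $\mu$ be the law obtained by placing each $x_{k+1}$ uniformly in $A_k$. We call a partial packing $x_J$ *regular* if
$$|Z_k^J-1|\le2N^{-0.6}\ \text{ for all }k,\qquad\int_{B(y)}w_N^J\le2p\ \text{ for all }y .$$

**Lemma 1.** *Fix a measurable $S\subset\mathbb T$ with $|S|\ge p$. With $\mu$-probability at least $1-e^{-\sqrt N}$, the following holds for every $J$ omitting at most $N^{0.1}$ labels: $x_J$ is regular, and $\int_Sw_N^J\le(1+N^{-0.2})|S|$.*

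*Proof.* Let $K(y,z)=(\mathbf 1_{B(y)}(z)-p)/(1-p)$, viewed also as an integral operator. Then $w_{k+1}=w_k(1-K(\cdot,x_{k+1}))$, and $x_{k+1}$ has conditional density $w_k/Z_k$. Define
$$D_k=Kw_k,\qquad C_k(y,u)=\int K(y,z)K(u,z)w_k(z)\,dz .$$
These satisfy
$$Z_{k+1}=Z_k-D_k(x_{k+1}),\qquad D_{k+1}(y)=D_k(y)-C_k(y,x_{k+1}).$$

A point is *free* at time $k$ if it is at distance at least $2r_0$ from $x_1,\dots,x_k$. Put $\epsilon_1=N^{-0.36}$ and $\epsilon_2=N^{-0.24}$. We call time $k$ *good* if

- (A) $|Z_k-1|\le N^{-0.6}$;
- (B) $|D_k(y)|\le\epsilon_1p$ for all free $y$;
- (C) $\int_{B(y)\cap B(u)}w_k\le(1+\epsilon_2)p^2$ whenever ${\rm dist}(y,u)\ge r_0$.

Time 0 is good by (4). We stop at the first bad time, and show that (A)–(C) hold there too, outside an event of small probability.

We use three technical facts.

- We have $w_k^J\le e^{O(d)}$ and $r_0\to0$. So $N+1$ balls of radius $2r_0$ carry mass less than $N^{-100}$. We drop errors of this size.
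- For the same reason, moving the centre of a ball by $e^{-d^2}$ has a negligible effect. It suffices to treat a net of $e^{O(d^3)}$ centres.
- We use Freedman's inequality [18]. If a martingale has increments at most $a$ and conditional variances at most $\sigma^2$, then during $N$ steps it stays below $C(\sigma N^{3/4}+aN^{1/2})$, except with probability $e^{-2\sqrt N}$.

There will be only $\exp(N^{0.1+o(1)})$ martingales, so the union bound gives the stated probability.

*Step 1: the kernel $C_k$.* Expanding the definition,
$$(1-p)^2C_k(y,u)=\int_{B(y)\cap B(u)}w_k-p^2Z_k-p(1-p)\big(D_k(y)+D_k(u)\big).$$
Let all times up to $k$ be good, and let $|D_k(y)|,|D_k(u)|\le2\epsilon_1p$ and ${\rm dist}(y,u)\ge r_0$. Then
$$-2p^2\le C_k(y,u)\le C\epsilon_2p^2,\qquad\int|K(y,\cdot)|\,w_k\le3p.\tag5$$
For $j\le k$ we also have $\int C_k(y,\cdot)w_j=K(w_kD_j)(y)=O(\epsilon_1p^2)$. A small mean and the upper bound in (5) together give
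$$\int|C_k(y,u)|\,w_j(u)\,du\le C\epsilon_2p^2.\tag6$$

*Step 2: the mass of a fixed set.* Fix a set $S'$ and a set of labels $J$. Put $X_k=N^{-10}+\int_{S'}w_k^J$. At a step belonging to $J$ we have $X_{k+1}=X_k(1+U)$, where
$$U=-X_k^{-1}\int_{S'}K(y,x_{k+1})w_k^J(y)\,dy\le2p .$$
By (B) and (5), its conditional moments are
$$\mathbb EU=-\frac1{X_kZ_k}\int_{S'}w_k^JD_k\le C\epsilon_1p,\qquad\mathbb EU^2=\frac1{X_k^2Z_k}\iint_{S'\times S'}C_k\,w_k^Jw_k^J\le Cp^2 .$$
Since $\ln(1+U)\le U$ and $Np=O(d)$, Freedman's inequality gives
$$\int_{S'}w_k^J\le\big(1+N^{-1/4+o(1)}\big)\big(|S'|+N^{-10}\big).\tag7$$
We apply this to $S$, to balls centred on the net, and to intersections of two such balls. With (4) it proves (C).

*Step 3: the function $D_k$.* For $y$ in the net, consider the increments $C_j(y,x_{j+1})$. Replace one by zero if ${\rm dist}(y,x_{j+1})<r_0$ or $|D_j(y)|>2\epsilon_1p$. By (5) and (6), they are bounded by $2p^2$ and have conditional variance at most $C\epsilon_2p^4$. The associated martingale is therefore bounded by $\beta=pN^{-0.37+o(1)}$.

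At the net point nearest to a free $y$, no replacement has occurred. Hence for free $y$,
$$D_k(y)=-\sum_{j<k}Z_j^{-1}K(w_jD_j)(y)+O(\beta).\tag8$$
A direct Gronwall estimate would lose a factor $e^{O(d)}$. We insert (8) into itself instead, and use (6):
$$K(w_jD_j)(y)=-\sum_{i<j}Z_i^{-1}\int C_j(y,u)w_i(u)D_i(u)\,du+O(p\beta)=O(N\epsilon_1\epsilon_2p^3+p\beta).$$
Thus $|D_k(y)|\le C(d^2\epsilon_2\epsilon_1p+d\beta)<\epsilon_1p$, which is (B).

*Step 4: the volume $Z_k$.* Put $Q_k=\int w_kD_k$. With $x=x_{k+1}$,
$$Q_{k+1}-Q_k=-2K(w_kD_k)(x)+\int K(x,y)C_k(x,y)w_k(y)\,dy .$$
The first term is $O(\epsilon_1p^2)$, and its conditional mean is $-2Z_k^{-1}\int w_kD_k^2=O(\epsilon_1^2p^2)$. The second term is $O(p^3)$. Freedman's inequality gives $|Q_k|\le pN^{-0.61+o(1)}$.

The increments of $Z_k$ are bounded by $\epsilon_1p$ and have conditional mean $-Q_k/Z_k$. So $|Z_k-1|\le N^{-0.61+o(1)}$, which proves (A).

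All times are therefore good. Finally, suppose $J$ omits $n\le N^{0.1}$ labels. The set $A_k^J\setminus A_k$ is covered by $n$ balls, so (7) gives
$$(1-p)^nZ_k\le Z_k^J\le Z_k+2np .$$
Together with (7), this proves the lemma. ∎

### 3.3 Proof of Theorem 1

On the set of packings, Lebesgue measure equals $(1-p)^{N(N-1)/2}e^W\mu$. Regular packings have $|W|\le3N^{0.4}$, so they belong to $\mathcal L$. Hence
$$\tfrac12e^{-3N^{0.4}}\le(1-p)^{-N(N-1)/2}|\mathcal L|\le e^{N^{0.45}},$$
which proves (a).

The same bounds give $\nu\le e^{2N^{0.45}}\mu$. This factor is much smaller than $e^{\sqrt N}$. Therefore **Lemma 1 holds under $\nu$, with failure probability $e^{-\sqrt N/2}$.**

We also need a stability property:

(S) If $x_J$ is regular and $J$ omits $n\le N^{0.1}$ labels, every packing which extends $x_J$ lies in $\mathcal L$.

Indeed such a packing has $Z_k\le(1-p)^{-n}Z_k^J\le1+3N^{-0.6}$.

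To prove (b), modify the chain by rejecting moves which leave $\mathcal L$. The modified chain is reversible for $\nu$. By (S), such a rejection can happen only when the $N-1$ other spheres form an irregular configuration. At each step this has probability at most $e^{-\sqrt N/2}$.

We turn to (c). With probability $1-o(1)$, the Poisson tree of depth $k$ has $n=N^{o(1)}$ vertices. Place its root uniformly in $\mathbb T$. We call the tree *clean* if its bonds are the only pairs of vertices, or of their images, at distance at most $R$.

Add the vertices one at a time, and put $p_R=R^dp_0=N^{-1+o(1)}$. By (3), each new vertex spoils cleanliness with probability $O(np_R)$. So the tree is clean with probability $1-o(1)$.

Fix a clean tree with $n=N^{o(1)}$ vertices, of which $n'$ have depth less than $k$. Its Poisson density is
$$N^{n-1}\exp\big(-Nn'(p_R-p_0)\big).$$
There are $(1-o(1))N^{n-1}$ ways to label its non-root vertices. It is enough to show that each labelling has $\nu$-density at least $(1-o(1))\exp(-Nn'(p_R-p_0))$.

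Let $J$ be the set of the other labels. These spheres must avoid a set $S$, made of $n'$ balls of radius $R$ and $n-n'$ balls of radius 1. Thus
$$|S|\le\bar p\equiv n'p_R+(n-n')p_0 .$$
Let $\mathcal Z$ be the set of regular packings of $J$. By (S), the density we want is at least
$$|\{z\in\mathcal Z:\ z\text{ avoids }S\}|\,/\,|\mathcal L| .$$
Under $\nu$ we have $x_J\in\mathcal Z$ with probability $1-o(1)$. Each of the $n$ remaining spheres then has available volume at most $(1+2N^{-0.6})(1-p)^{N-n}$. So
$$|\mathcal L|\le(1+o(1))\,|\mathcal Z|\,e^{-Nnp_0}.\tag9$$

For $i\in J$, let $\mathcal Z_i$ be the set of packings of $J$ for which $J\setminus\{i\}$ satisfies both conclusions of Lemma 1. Any $z\in\mathcal Z\cup\mathcal Z_i$ has a set of extensions of volume at least $e^{-O(nd)}$, because each insertion removes only a fraction $O(p)$ of the available space. By (S), these extensions all lie in $\mathcal L$.

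If $z$ belongs to just one of $\mathcal Z$ and $\mathcal Z_i$, all its extensions belong to the failure event of Lemma 1. With (9) this gives
$$|\mathcal Z\,\triangle\,\mathcal Z_i|\le e^{-\sqrt N/3}|\mathcal Z| .$$

Membership of $\mathcal Z_i$ puts no condition on $z_i$ except that it be available. So in $\mathcal Z_i$, given the other spheres, $z_i$ falls in $S$ with probability at most $(1+2N^{-0.2})\bar p$. Imposing the avoidance of $S$ on one sphere after another, we obtain
$$\frac{|\{z\in\mathcal Z:\ z\text{ avoids }S\}|}{|\mathcal Z|}\ge\big(1-(1+2N^{-0.2})\bar p\big)^N-Ne^{-\sqrt N/3}=(1-o(1))e^{-N\bar p}.$$
Here we used $N\bar p=N^{o(1)}$. Combining this with (9) gives the required density, and proves (c). ∎

## 4 Solution of the cage problem

We blur the configuration with a Gaussian noise as large as the cage, and try to reconstruct it. Two independent noises produce two replicas. We shall show that the replicas converge to the same point, which is the centre of the cage.

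### 4.1 The overlap of the two replicas

Let $\Delta$ be as in Theorem 2, and put $v=\Delta/2$. Equation (2) becomes $\hat\varphi vI=1$. For a standard normal $G$, a Gaussian change of variables gives
$$\int_0^\infty e^y\,\mathbb Ef(y+v+\sqrt\Delta\,G)\,dy=\int_{\mathbb R}e^yq\,f\,dy.\tag{10}$$
We also need
$$\int e^yq\,(\psi+\psi')=-I,\qquad\frac{dI}{d\Delta}=-\int e^yq\,\psi'^2.\tag{11}$$

The first identity is an integration by parts. For the second, note that $\partial_\Delta q=\frac12(q''+q')$, and that this operator is symmetric for the weight $e^y$. Hence
$$\frac{dI}{d\Delta}=\int e^yq\,\big[\psi'^2+2\psi\psi''+2(1+\psi)\psi\psi'\big].$$
Integrating the term $\psi\psi''$ by parts gives (11).

For standard normals $G,G'$ with correlation $c/v$, define
$$H(c)=\hat\varphi v^2\int_0^\infty e^y\,\mathbb E\big[\psi(y+v+\sqrt\Delta\,G)\,\psi(y+v+\sqrt\Delta\,G')\big]\,dy .$$
Set $c_0=0$ and $c_{t+1}=H(c_t)$. We claim that
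$$c_t\uparrow v.\tag{12}$$

The Hermite expansion shows that $H$ is a power series with nonnegative coefficients, and $H(0)>0$. By (10), $H(v)=v$. By (10) and (11), $H'(v)=-2\hat\varphi v^2\,dI/d\Delta$.

At the smallest solution of (2) we have $F'\ge0$, that is $-dI/d\Delta\le I/(2v)$. Therefore $H'(v)\le1$. By convexity, $H(c)\ge c$ on $[0,v]$. Equality at some $c<v$ would force $H$ to be the identity, contradicting $H(0)>0$. This proves (12).

### 4.2 The reconstruction

Let $Y_j=x_j+\xi_j/d$, with independent $\xi_j\sim\mathcal N(0,v\mathbb 1_d)$. Fix a large number $\ell$. We *select* the bonds with $d(|Y_j+\lambda-Y_i|-1)\le\ell$. We then unroll in $\mathbb R^d$ the tree of non-backtracking selected paths of length at most $k$ from sphere $i$.

Let $\psi_\ell$ equal $\psi$ on $[-\ell,\infty)$ and be bounded by $C\ell$, with first and second derivatives bounded uniformly in $\ell$. At each vertex $a$, with children $j$, we start from $\hat x_a^0=Y_a$ and $m_j^{-1}=0$, and iterate
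$$m_j^t=-v\,\psi_\ell\big(d(|\hat x_j^t-\hat x_a^t|-1)+m_j^{t-1}\big),$$
$$\hat x_a^{t+1}=\Pi_a\Big[\hat x_a^t+\frac1d\sum_jm_j^t\,(\hat x_j^t-\hat x_a^t)\Big].\tag{13}$$
Here $\Pi_a$ is the projection on the ball of radius $3\sqrt{v/d}$ around $Y_a$. The term $m_j^{t-1}$ removes the Onsager reaction.

The result $\hat x_i^k$ is a function of $Y$ alone, and $\hat x_i^k-Y_i$ is bounded and periodic. Write $e^t=d(\hat x_i^t-x_i)$. Let $e'^t$ be the same quantity for an independent noise.

**Lemma 2.** *Let $x\sim\nu$ and fix $k$. As $d\to\infty$ and then $\ell\to\infty$,*
$$\mathbb E|e^k|^2/d\to v,\qquad\mathbb E\,e^k\!\cdot e'^k/d\to c_k .$$

*Proof.* Call $y=d(|r|-1)$ the gap of a bond vector $r$. The blurred gap is at least $y+\mathcal N(0,2v)$. So a bond of gap $y>\ell$ is selected with probability at most $e^{-(y-\ell)^2/4v}$.

By (1), the expected number of selected bonds in the whole box with gap above $h$ is at most $N^{O(1)}e^{-ch^2}=o(1)$. By Theorem 1(c) we may therefore work on the Poisson tree. Since $|e^t|\le|\xi_i|+3\sqrt{vd}$, it suffices to prove convergence in probability.

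We call a random number *small* if the limit superior of $\mathbb E\min(|\cdot|,1)$ as $d\to\infty$ is at most $Ce^{-c\ell^2}$. The constants may depend on $k$. A vector is small if its norm divided by $\sqrt d$ is small. Smallness survives sums, square roots and multiplication by $e^{C\ell}$.

We prove by induction on $t$ that the Gram matrix of $(e^t,e'^t)/\sqrt d$ differs by a small amount from
$$\Sigma_t=\begin{pmatrix}v&c_t\\c_t&v\end{pmatrix}.$$
This is clear for $t=0$. Assume it up to time $t$; it then applies also to the children of the root.

The children have gaps $y_j$, with intensity $\hat\varphi d(1+y/d)^{d-1}dy$, and independent uniform directions $n_j$. Their errors $e_j^s$ are computed in their own subtrees. These errors are independent of the bonds and of the noise at the root, and their laws are rotation invariant.

Consequently the projections $\zeta_j^s=n_j\cdot e_j^s$ are independent of the $n_j$ and $y_j$. For $s\le t$, the pair $(\zeta_j^s,\zeta_j'^s)$ has law $\mathcal N(0,\Sigma_s)$, up to a small error in the quadratic Wasserstein distance.

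*An ideal iteration.* Keep all children with $y_j\le2\ell$, selected or not. Their number is $(\alpha+o(1))d$, where $\alpha=\hat\varphi(e^{2\ell}-1)$. Multiplying the $n_j$ by independent radial factors $1+o(1)$, we obtain the rows of a matrix $A$ with independent $\mathcal N(0,1/d)$ entries.

For each of the two noises, start from $E^0=\xi_i$ and $M^{-1}=0$, and define
$$b^s=AE^s-M^{s-1},\qquad g_j^s=y_j+v+\zeta_j^s-b_j^s,\qquad M_j^s=-v\psi_\ell(g_j^s),$$
$$E^{s+1}=A^{\sf T}M^s-\Big(\frac vd\sum_j\psi_\ell'(g_j^s)\Big)E^s.\tag{14}$$

This is an approximate message passing iteration with two columns. Its nonlinearity is Lipschitz, and its side variables $(y_j,\zeta_j)$ are independent of $A$ and identically distributed. We pass to a subsequence along which their law converges.

The state evolution theorem ([15], Theorem 1 and its rectangular form) then says the following. Empirical averages of locally Lipschitz functions of quadratic growth of $(b_j^s,b_j'^s,y_j,\zeta_j)$ converge to expectations. In these, $(b^s,b'^s)$ is a centred Gaussian pair independent of the side variables, whose covariance is the limiting Gram matrix of $(E^s,E'^s)/\sqrt d$. The next Gram matrix is $\alpha$ times the matrix of second moments of $(M^s,M'^s)$.

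Thus $(g^s,g'^s)$ is, up to small errors, $y+v$ plus a Gaussian pair of covariance $2\Sigma_s$. Removing the cutoffs $y\le2\ell$ and $\psi_\ell$ costs a small error, because $\psi$ has Gaussian decay at $+\infty$ and linear growth at $-\infty$.

By (10) and the definition of $H$, the Gram matrix of (14) at time $s+1$ is $\Sigma_{s+1}$, up to a small error. By (10), (11) and $\hat\varphi vI=1$,
$$1+\frac vd\sum_j(\psi_\ell+\psi_\ell')(g_j^s)\quad\text{is small}.\tag{15}$$

*Comparison with (13).* Put $m_j^s=0$ for unselected children. We show successively, for $s=0,\dots,t$, that $m^s-M^s$ and $e^{s+1}-E^{s+1}$ are small.

With probability $1-o(1)$, all errors have norm $O(\sqrt d)$. Also $A$ and the matrix with rows $e_j^s/\sqrt d$ have operator norm at most $e^{C\ell}$, since their rows have independent uniform directions and bounded lengths.

For the children with $y_j\le2\ell$, Taylor expansion of the norm gives
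$$d(|\hat x_j^s-\hat x_i^s|-1)=y_j+n_j\cdot(e_j^s-e^s)+\frac{|e_j^s-e^s|^2}{2d}+O\Big(\frac{1+|n_j\cdot(e_j^s-e^s)|}{\sqrt d}\Big).$$
The operator norm bounds make the remainder and the cross terms $e_j^s\cdot e^s/d$ small, as vectors indexed by $j$. By induction, the quadratic term equals $v$ up to a small vector. So on the selected children, the argument of $\psi_\ell$ in (13) differs from $g^s$ by a small vector.

On the unselected children with $y_j\le2\ell$, the vector $M^s$ is itself small. Those with $y_j\le\ell/2$ form a small fraction, since their blurred gap exceeds $\ell$. Those with $y_j>\ell/2$ contribute little by state evolution and the decay of $\psi$. This proves that $m^s-M^s$ is small.

Before projection, the update of the error is
$$e^{s+1}=e^s+\sum_jm_j^s\Big[\Big(1+\frac{y_j}d\Big)n_j+\frac{e_j^s-e^s}d\Big].\tag{16}$$

Consider first the selected children with $y_j>2\ell$, which are absent from (14). Their expected number is at most
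$$\hat\varphi d\int_{2\ell}^\infty e^{y-(y-\ell)^2/4v}\,dy\le Cd\,e^{-c\ell^2}.$$
Since $|m_j^s|\le C\ell$, their terms $(e_j^s-e^s)/d$ sum to a small vector.

Split their directions $n_j$ along $\xi_i$ and orthogonally to it. The parallel parts have a small sum, by the Cauchy–Schwarz inequality and $\mathbb E(n_j\cdot\xi_i)^2/|\xi_i|^2=1/d$. Selection is unchanged if each branch is rotated independently about $\xi_i$. The orthogonal parts therefore have independent uniform directions and form a matrix of bounded operator norm. Their sum is small as well.

For the other children, the sum $\sum_jm_j^se_j^s/d$ is small by the operator norm bound. Up to a small vector, (16) is then
$$A^{\sf T}M^s+\Big(1-\frac1d\sum_jM_j^s\Big)E^s .$$
By (15), this is $E^{s+1}$ up to a small vector. Its distance from $\xi_i$ is at most $2\sqrt{vd}$ plus a small multiple of $\sqrt d$. So $\Pi_i$ is inactive except with small probability, and the induction is complete. ∎

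### 4.3 Proof of Theorem 2

We define the centre of the cage by averaging over the noise:
$$\bar x_i(x)=\mathbb E[\hat x_i^k\mid x].$$
This makes sense for every $x$, packing or not, and $f=\bar x_i-x_i$ is a function on $\mathbb T^N$. Lemma 2 gives
$$d\,\mathbb E|f|^2=c_k+o(1),\qquad d\,\mathbb E\,{\rm Var}(\hat x_i^k\mid x)=v-c_k+o(1).\tag{17}$$
Here the variance is summed over coordinates, and $o(1)$ refers to $d\to\infty$ followed by $\ell\to\infty$.

By Theorem 1(b) we may replace the dynamics by the chain restricted to $\mathcal L$, which is reversible for $\nu$. Indeed $T$ and the fourth moments of the displacements are at most polynomial in $N$, so the failure of the coupling contributes $o(1/d)$.

*One step.* Write $Y=x+\sigma G$, with $\sigma=\sqrt v/d$ and $G$ standard Gaussian. Put $f_l=\mathbb E[\hat x_i^k\mid x,G_l]-\bar x_i$. These functions are orthogonal, so
$$\sum_l\mathbb E_G|f_l|^2\le{\rm Var}(\hat x_i^k\mid x).$$
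Moving sphere $l$ by $\delta$ changes $\bar x_i$ by
$$\mathbb E_G[f_l\,(L-1)],\qquad L=\exp\big(\delta\cdot G_l/\sigma-|\delta|^2/2\sigma^2\big).$$

Split $L-1$ into $\delta\cdot G_l/\sigma$ and a remainder. By Bessel's inequality, the first part contributes at most $(\eta^2/\sigma^2)\,\mathbb E_G|f_l|^2$ to the mean square over $\delta$.

The remainder has second moment $e^a-1-a$, where $a=|\delta|^2/\sigma^2$. Since $\eta\le\eta_0d^{-2}$, its average over $\delta$ is at most $C(d\eta^2/\sigma^2)^2\le C\eta^2/\sigma^2$.

Rejections can only reduce the mean square. So the increment $\Gamma$ of $\bar x_i$ in one step satisfies
$$\mathbb E|\Gamma|^2\le\frac{Cd^2\eta^2}N\,\mathbb E\,{\rm Var}(\hat x_i^k\mid x),\tag{18}$$
where $C$ depends only on $v$ and $\eta_0$.

*Many steps.* The increments $\Gamma_s$ are odd under time reversal, so a standard argument applies [19]. Let $P$ be the transition operator and $u(x)=\mathbb E[\Gamma\mid x]$. Reversibility gives $\mathbb E\,\Gamma_s\cdot\Gamma_{s'}=-\langle u,P^{s'-s-1}u\rangle$ for $s<s'$. Therefore
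$$\mathbb E\Big|\sum_{s=1}^T\Gamma_s\Big|^2=T\,\mathbb E|\Gamma|^2-2\sum_{n=0}^{T-2}\langle u,(1+P+\dots+P^n)u\rangle\le T\,\mathbb E|\Gamma|^2,$$
because the spectrum of $P$ lies in $[-1,1]$. By (17) and (18),
$$d\,\mathbb E|\bar x_i(x(T))-\bar x_i(x(0))|^2\le C\tau\,(v-c_k+o(1)).$$

Since $T$ is even, $\langle f,P^Tf\rangle\ge0$. Hence
$$d\,\mathbb E|f(x(T))-f(x(0))|^2\le2c_k+o(1).$$
We now use $x_i=\bar x_i-f$ and the triangle inequality, and let $d\to\infty$ and then $\ell\to\infty$:
$$\limsup_{d\to\infty}\Big(d\,\mathbb E|x_i(T)-x_i(0)|^2\Big)^{1/2}\le\sqrt{2c_k}+\sqrt{C\tau(v-c_k)} .$$
The left side does not depend on $k$. By (12), the right side tends to $\sqrt{2v}=\sqrt\Delta$ as $k\to\infty$. This proves Theorem 2. ∎

## 5 Conclusions

For identical Euclidean hard spheres in high dimension, the supercooled liquid assumed by replica theory exists. Whenever the $m=1$ cage equation has a solution, the dynamics of this liquid is arrested. This proves the implication proposed in [1], with the cage equation (2) in place of the hypernetted chain closure. No replica continuation, closure or random interaction enters the argument.

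Several questions remain open. We have not shown that the spheres diffuse below $\hat\varphi_d$, nor that the plateau equals $\Delta$ rather than lying below it. Dynamical mean field theory predicts both [7]. The limit $d\to\infty$ is taken at fixed rescaled time, so we say nothing about activated escape or about three dimensions. We have not treated soft spheres or the thermodynamics of the ideal glass, and we do not know whether $\mathcal L$ carries most of the unrestricted Gibbs measure.

The smallness of the moves is used in (18), and it should be essential. Dynamics which insert and delete spheres are conjectured to arrest only at $\hat\varphi\sim\frac12\ln d$ [20]. Theorem 1(b) holds for moves of any length, so the liquid constructed here may also be a starting point for studying nonlocal dynamics.
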